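\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\bar}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem*{qu}{\bf Conjecture}
\numberwithin{equation}{section}

\title[Goodness and diameter of the Weil-Petersson metric]
{On the goodness of the Weil-Petersson metric and the diameter
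of the moduli space of Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

In this paper we study the Weil-Petersson metric near the boundary of
the moduli space of polarized Calabi-Yau manifolds, starting from the
work of Lu and Sun~\cite{LS}. There are two main results. The first is
that the metric is good in the sense of Mumford, for any number of
moduli. The second is that the boundary need not contain a single point
at infinite distance: there are non-rigid Calabi-Yau threefolds whose
moduli spaces have finite diameter.

Let $\bar M$ be a complex manifold, $Y$ a divisor of normal crossings,
and $M=\bar M\setminus Y$. Mumford~\cite{Mu} calls a Hermitian metric
good if, in the holomorphic frames of a bundle on $\bar M$, the metric
has logarithmic growth and its connection and curvature matrices have
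Poincar\'e growth. He showed that the Chern forms of such a metric
represent the Chern classes, and that the invariant metrics on
automorphic bundles over locally symmetric varieties are good. Lu and Sun
left open whether the Weil-Petersson metric, or even its volume form, is
good. They proved the rationality of the volume and of the integrals of
the Ricci form by a cut-off argument instead. Lu and Douglas~\cite{LD}
extended this to all Chern forms, and the Chern forms of the Hodge
bundles had been treated by Cattani-Kaplan-Schmid~\cite{CKS} and
Koll\'ar~\cite{Ko}. None of these arguments goes through goodness. The
curvature of a Hodge bundle is bounded by the Poincar\'e metric when it
is measured in the Hodge norm, but the passage to a holomorphic frame
costs powers of the logarithm, which Mumford's definition does not allow.

We prove that no logarithm is lost.

\begin{theorem}\label{thm11}
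Consider a polarized rational variation of Hodge structure on $M$ with
unipotent local monodromy along $Y$, and let $\bar F^p$ be the canonical
extensions of the Hodge bundles. Then for every $p$, the Hodge norm is a
good metric on $\bar E^p=\bar F^p/\bar F^{p+1}$. Moreover, the
coefficients of its connection matrix in the Poincar\'e coframe have
bounded derivatives of all orders along the dual frame.
\end{theorem}

After removing a divisor and passing to a finite covering, a moduli space
of polarized Calabi-Yau $n$-folds becomes a manifold $M$ as in the
theorem (see \cite[\S 4]{LS}). In this setting we have

\begin{cor}\label{cor11}
The Weil-Petersson metric is a good metric on the extension
$\Hom(\bar E^n,\bar E^{n-1})$ of $TM$, and its volume form is a good
metric on the determinant of this bundle.
\end{cor}

Thus Mumford's theorem applies directly to the moduli space. The bounds
on the higher derivatives are of the kind that Burgos Gil, Kramer and
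K\"uhn~\cite{BKK} use to define arithmetic Chern classes of automorphic
bundles.

The entries of the metric are rational functions of the $\log|t_j|$,
where the $t_j$ are local equations of $Y$. To such a function we attach
one degree for each stratum of $Y$, and we show that it is bounded if all
its degrees are nonpositive. Differentiation does not raise the degrees.
This reduces the theorem to a statement about one mixed Hodge structure,
which we prove by scaling the rows and the columns of a Gram matrix
according to the two different indices of Deligne's bigrading.

Goodness is an upper bound for the metric at infinity. In the other
direction, Wang~\cite{Wa} gave a Hodge theoretic criterion for a
one-parameter degeneration to be at infinite distance, and
Monnee~\cite{Mo} recently extended it to several parameters. It is
commonly assumed that such degenerations always exist. Ooguri and Vafa
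conjectured that the moduli spaces of string theory have infinite
diameter unless they are points \cite[Conjecture 1]{OV}. For the complex
moduli of a Calabi-Yau threefold they expected this from mirror symmetry
\cite[\S 3.1, Example v]{OV}. Our second theorem shows that it fails.

\begin{theorem}\label{thm12}
There are smooth, projective, simply connected Calabi-Yau threefolds $X$
with $(h^{1,1},h^{2,1})=(20,2)$ and with $(h^{1,1},h^{2,1})=(41,1)$
having the following property. For every ample line bundle $L$ on $X$,
the connected moduli space of polarized Calabi-Yau manifolds containing
$(X,L)$ has finite Weil-Petersson diameter, and every one-parameter
algebraic degeneration in it is at finite distance.
\end{theorem}

In particular these threefolds have no large complex structure limit. By
the theorems of Tosatti~\cite{Tos} and Takayama~\cite{Ta}, their
polarized Ricci-flat metrics do not collapse in any algebraic
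degeneration.

\begin{rem}
In physical terms, Theorem~\ref{thm12} disproves the conjecture of Ooguri
and Vafa for the vector multiplet moduli space of the type IIB string. It
does not contradict the conjecture for the product of this space with the
hypermultiplet moduli space, which contains the dilaton.
\end{rem}

The threefolds are fibered by K3 surfaces whose periods lie on the
Shimura curve of discriminant $15$. They are obtained by pulling back one
family by polynomials of degree $3$ and $2$. Since the curve is compact,
the K3 surfaces cannot go to infinity. Since the Hodge bundle of the
curve has degree $2/3$, a degenerating polynomial cannot divide the total
degree $2$ into two equal halves, which is the other way to reach
infinite distance.

Several earlier works are close to this paper. Over a curve, the growth
of the Hodge norms and of their curvature follows from Schmid's
theorems~\cite{Sc}; see Peters~\cite{Pe}. Todorov~\cite{To} treats the
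goodness of the line bundle $F^n$, whose curvature is the Weil-Petersson
form; this does not involve the connection or the curvature of the
Weil-Petersson metric. The idea of viewing Hodge inner products as
quotients of polynomials in the logarithms, and of testing inequalities
between them on one-variable degenerations, is due to Bakker, Klingler
and Tsimerman \cite[\S 4]{BKT}, who used it for flat frames. Calabi-Yau
threefolds were built as pull-backs of K3 families over modular curves by
Doran, Harder, Novoseltsev and Thompson~\cite{DHNT}, and K3 families over
Shimura curves were studied by Elkies~\cite{El}. Families without
maximally unipotent monodromy were found by Rohde~\cite{Ro},
Garbagnati-van Geemen~\cite{GvG} and Cynk-van Straten~\cite{CvS}. That
property is weaker than finite diameter. However, for $h^{2,1}=1$ Wang's
criterion can be read off from the Picard-Fuchs operator, and we believe
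that a one-parameter example of finite diameter is implicit in the
computer calculations of \cite{CvS} (arrangement 153). We know of no
earlier statement of this consequence, and of no earlier example with
more than one modulus.

The paper is organized as follows. In \S\ref{pre} we recall the results
from Hodge theory that we use. In \S\ref{deg} we define the degrees along
the boundary, and in \S\ref{good} we prove Theorem~\ref{thm11}. In
\S\ref{k3} we construct the family of K3 surfaces, and in \S\ref{diam} we
prove Theorem~\ref{thm12}. The last two sections do not depend on
\S\ref{deg} and \S\ref{good}.

\section{Preliminaries}\label{pre}

We write $f\asymp g$ if $f/g$ lies between two positive constants. Fix a
point of $Y$, and coordinates $t=(t_1,\dots,t_m)$ centered there such
that $Y=\{t_1\cdots t_k=0\}$. For $j\leq k$ put
\[
z_j=\frac{\log t_j}{2\pi i},\qquad y_j={\rm Im}\,z_j=-\frac{\log|t_j|}{2\pi}.
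\]
The Poincar\'e frame and coframe are
\[
\xi_j=y_jt_j\frac{\pa}{\pa t_j},\quad \eta_j=\frac{dt_j}{y_jt_j}\quad(j\leq k),
\qquad
\xi_j=\frac{\pa}{\pa t_j},\quad \eta_j=dt_j\quad(j>k),
\]
together with their conjugates. A form has Poincar\'e growth if its
coefficients in the $\eta_j,\bar\eta_j$ are bounded near $0$. Note that
$d\eta_j$ has Poincar\'e growth.

\begin{definition}[\cite{Mu}]
Let $\bar E$ be a holomorphic vector bundle on $\bar M$. A Hermitian
metric on $\bar E|_M$ is good if, near every point of $Y$, its matrix $h$
in any holomorphic frame of $\bar E$ satisfies:
\begin{enumerate}
\item the entries of $h$ and $(\det h)^{-1}$ are bounded by a power of
$y_1+\dots+y_k$;
\item the entries of $\pa h\cdot h^{-1}$ and their exterior derivatives
have Poincar\'e growth.
\end{enumerate}
\end{definition}

Consider a variation as in Theorem~\ref{thm11}, of weight $n$, with
reference fiber $V$ and polarization $Q$. After a Tate twist we may
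assume that $F^0=V_\C$. Let $S(u,v)=i^{-n}Q(u,\bar v)$. The Hodge
decomposition is orthogonal for the flat Hermitian form $S$, and the
Hodge norm on $H^{p,n-p}$ is given by $(-1)^pS$.

Let $N_1,\dots,N_k$ be the logarithms of the monodromy operators. By the
Nilpotent Orbit theorem, the Hodge filtration is
$e^{\sum z_jN_j}\Psi(t)$, where $\Psi$ is holomorphic on the whole
polydisc. The sections of $\bar F^p$ are the
$\tilde a=e^{\sum z_jN_j}a(t)$ with $a(t)\in\Psi^p(t)$ holomorphic. For
two such sections,
\begin{equation}\label{gram}
S(\tilde a,\tilde b)=S\big(e^{2i\sum y_jN_j}a(t),\,b(t)\big).
\end{equation}
For a nonempty $J\subset\{1,\dots,k\}$, let $Y_J$ be the stratum on
which, for $j\leq k$, we have $t_j=0$ exactly when $j\in J$. On $Y_J$ put
$\Psi_J(t)=e^{\sum_{j\notin J}z_jN_j}\Psi(t)$. Let $\Sigma$ be the sector
$y_1\geq\dots\geq y_k\geq1$ in a small polydisc. For $\ell\in\Z^k$ put
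\[
m_\ell=(y_1/y_2)^{\ell_1}\cdots(y_{k-1}/y_k)^{\ell_{k-1}}y_k^{\ell_k}.
\]
On $\Sigma$, this is nondecreasing in each $\ell_j$.

\begin{theorem}[\cite{Sc}, \cite{CK}, \cite{CKS}, \cite{Ka}]\label{hodge}
With the above notation, we have:
\begin{enumerate}
\item The filtrations $e^{\sum z_jN_j}\Psi(0)$, and
$e^{\sum_{j\in J}z_jN_j}\Psi_J(t)$ for fixed $t\in Y_J$, are polarized
variations of Hodge structure when the $y_j$ in question are large.
\item All $N=\sum_{j\in J}\alpha_jN_j$ with $\alpha_j>0$ have the same
weight filtration $W^J$, which we center at $n$. For $t\in Y_J$, the pair
$(W^J,\Psi_J(t))$ is a mixed Hodge structure polarized by each such $N$.
\item If $(W,F)$ is a mixed Hodge structure polarized by $N$ and split
over $\R$, then $e^{iN}F$ is a polarized Hodge structure.
\item Write $W^j=W^{\{1,\dots,j\}}$. There is a decomposition
$V_\C=\bigoplus_{\ell\in\Z^k}V_\ell$ with
$W^j_{n+r}=\bigoplus_{\ell_j\leq r}V_\ell$, such that on $\Sigma$
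\[
\|e^{\sum z_jN_j}v\|^2\asymp\sum_\ell|v_\ell|^2m_\ell ,
\]
where $\|\cdot\|$ is the Hodge norm and $|\cdot|$ is a fixed norm.
\end{enumerate}
\end{theorem}

Part (3) is \cite[Lemma 3.12]{CKS}. Part (4) is
\cite[Theorem 3.4.2]{Ka}; see also \cite[Theorem 5.21]{CKS}. It is
uniform in $t_{k+1},\dots,t_m$, as one sees by regarding these as
boundary coordinates with $N_j=0$. Every $N_j$ preserves $W^J$, and
lowers it by $2$ if $j\in J$. Also $S(W^J_{n+r},W^J_{n+s})=0$ for
$r+s<0$.

Finally, a mixed Hodge structure $(W,F)$ polarized by $N$ has Deligne's
bigrading $V_\C=\bigoplus I^{p,q}$. It splits both filtrations, and
\begin{equation}\label{deligne}
\begin{gathered}
\bar{I^{p,q}}\subset I^{q,p}\oplus\bigoplus_{r<q,\,s<p}I^{r,s},\qquad
NI^{p,q}\subset I^{p-1,q-1},\\
Q(I^{p,q},I^{r,s})=0\quad\text{unless } p+r=q+s=n.
\end{gathered}
\end{equation}

\section{Degrees along the boundary}\label{deg}

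The purpose of this section is to construct a ring of bounded functions
that is closed under the derivations $\xi_j$ and $\bar\xi_j$.

Let $\mathcal A$ be the ring of germs at $0$ of complex-valued real
analytic functions of $t$. The functions $y_j$ are algebraically
independent over $\mathcal A$, because continuing $t_j$ around the origin
with $\bar t_j$ fixed adds a nonzero constant to $y_j$. So
$\mathcal A[y]$ is a polynomial ring.

\begin{definition}
For $f\in\mathcal A[y]$, let $f_J$ be the polynomial obtained by
restricting the coefficients of $f$ to $\{t_j=0,\ j\in J\}$. We define
$\deg_Jf$ to be the total degree of $f_J$ in the variables $y_j$,
$j\in J$. The degree of $0$ is $-\infty$.
\end{definition}

We regard $f_J$ as a polynomial in the $y_j$, $j\in J$, whose
coefficients are real analytic functions on the connected manifold $Y_J$.
Hence $\deg_J$ is additive on products, and it can be computed on any
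nonempty open subset of $Y_J$. We write $\deg_j$ for
$\deg_{\{1,\dots,j\}}$.

\begin{lemma}\label{upper}
If $f\in\mathcal A[y]$ and $\deg_jf\leq\ell_j$ for $1\leq j\leq k$, then
$|f|\leq Cm_\ell$ on $\Sigma$.
\end{lemma}

{\bf Proof.} Consider a term $c(t)y^\alpha$ of $f$. We have
$y^\alpha/m_\ell=m_e$, where $e_j=\alpha_1+\dots+\alpha_j-\ell_j$. If all
$e_j\leq0$, there is nothing to prove. Otherwise let $j$ be the least
index with $e_j>0$. Then $m_e$ is bounded by a power of $y_j$ on
$\Sigma$. By the assumption, $c$ vanishes on $t_1=\dots=t_j=0$, so
$|c|\leq Ce^{-2\pi y_j}$ on $\Sigma$. Thus $c\,m_e$ is bounded.
\qed

\medskip
Let $\Delta_p$ be the determinant of the matrix of $S$ in a holomorphic
frame of $\bar F^p$. By \eqref{gram}, $\Delta_p\in\mathcal A[y]$. By
Theorem~\ref{hodge}(1), none of the restrictions $(\Delta_p)_J$ is zero.

\begin{lemma}\label{lower}
Let $d_j=\deg_j\Delta_p$. Then $|\Delta_p|\geq c\,m_d$ on $\Sigma$ for
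some $c>0$.
\end{lemma}

{\bf Proof.} Replacing the variation by an exterior power, we may assume
that $F^p$ is a line bundle. Then $\Delta_p=S(\tilde a,\tilde a)
=\pm\|\tilde a\|^2$ for a generator $\tilde a$. Let $\ell_j$ be the least
integer such that $a(0)\in W^j_{n+\ell_j}$.

We first show that $d_j\leq\ell_j$. By Hodge symmetry, any mixed Hodge
structure $(W,F)$ with $F^0=V_\C$ satisfies
\[
\sum_{q\geq1}\dim(F^q\cap W_l)=\frac12\sum_{r\leq l}r\dim\Gr^W_r .
\]
Let $J=\{1,\dots,j\}$. By Theorem~\ref{hodge}(2), applied to the
variation and to its nilpotent orbit at $0$, this formula holds for
$(W^J,\Psi_J(t))$ with $t\in Y_J$, and for
$(W^J,e^{\sum_{i\notin J}z_iN_i}\Psi(0))$ with $y_i$ large. The
exponential factors preserve $W^J$. Therefore
\[
\sum_{q\geq1}\dim(\Psi^q(t)\cap W^J_l)=\sum_{q\geq1}\dim(\Psi^q(0)\cap W^J_l).
\]
For $t$ near $0$, each term on the left is at most the corresponding term
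on the right, so the terms are equal. In particular
$a(t)\in W^J_{n+\ell_j}$ on $Y_J$. A product of the $N_i$ containing more
than $\ell_j$ factors with $i\in J$ maps $a(t)$ into $W^J_{n-\ell_j-2}$,
which is orthogonal to $a(t)$. Now \eqref{gram} gives $d_j\leq\ell_j$.

Next we show that the component $a(0)_\ell$ in Theorem~\ref{hodge}(4) is
not zero. If it were, $a(0)$ would lie in $\sum_jW^j_{n+\ell_j-1}$. Each
summand is built from kernels and images of powers of $N_1+\dots+N_j$,
and so it is a mixed Hodge substructure of $(W^k,\Psi(0))$. The map from
the direct sum onto the sum is strict for the Hodge filtration. Hence one
of the summands meets the line $\Psi^p(0)=\C a(0)$ nontrivially. This
contradicts the choice of $\ell_j$.

Thus $|a(t)_\ell|$ is bounded below near $0$, and Theorem~\ref{hodge}(4)
gives $|\Delta_p|\geq c\,m_\ell\geq c\,m_d$.
\qed

\medskip
Let $\mathcal R$ be the ring obtained from $\mathcal A[y]$ by inverting
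all the $\Delta_p$. The restriction $f\mapsto f_J$ and the degree
$\deg_J$ extend to $\mathcal R$. Put
\[
\mathcal B=\{f\in\mathcal R:\ \deg_Jf\leq0\text{ for all nonempty }J\}.
\]

\begin{prop}\label{ring}
The elements of $\mathcal R$ are bounded by powers of $y_1+\dots+y_k$,
and the elements of $\mathcal B$ are bounded. Both rings are preserved by
all the $\xi_j$ and $\bar\xi_j$.
\end{prop}

{\bf Proof.} The first sentence follows from Lemmas~\ref{upper}
and~\ref{lower}, applied to the $k!$ orderings of the coordinates. For
$j\leq k$ we have
\[
\xi_j(c\,y^\alpha)=y_jt_j\frac{\pa c}{\pa t_j}\,y^\alpha
-\frac{\alpha_j}{4\pi}\,c\,y^\alpha .
\]
So $\xi_j$ preserves $\mathcal A[y]$, and the same is clear for $j>k$.
Moreover $(\xi_jf)_J=\xi_jf_J$, where on the right $\xi_j$ means
$-\frac1{4\pi}y_j\pa/\pa y_j$ if $j\in J$, and acts on the coefficients
as a vector field on $Y_J$ if $j\notin J$. In neither case is the degree
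raised. By the quotient rule the same holds on $\mathcal R$. The argument
for $\bar\xi_j$ is identical.
\qed

\section{Goodness of the Weil-Petersson metric}\label{good}

In this section we prove that the coefficients of the connection matrix
belong to $\mathcal B$. The following lemma is the key step. The
Cauchy-Schwarz inequality would only give the exponent $(l_a+l_b)/2$ in
it.

\begin{lemma}\label{key}
Let $(W,F)$ be a mixed Hodge structure polarized by $N$. Let $\{e_a\}$ be
a basis of $\Gr_F^p$ adapted to the filtration induced by $W$, and let
$n+l_a$ be the weight of $e_a$. Let $h(\tau)$ be the matrix of the Hodge
norm of $e^{i\tau N}F$ on the $p$-th graded piece, in the basis
$e^{i\tau N}e_a$. Then, as $\tau\to+\infty$,
\[
h_{ab}(\tau)=O(\tau^{\min(l_a,l_b)}),\qquad
\det h(\tau)\asymp\tau^{\sum l_a}.
\]
\end{lemma}

{\bf Proof.} Both estimates are preserved by a change of adapted basis.
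So we may choose a basis $v_a\in I^{p_a,q_a}$ of $V_\C$, and take for the
$e_a$ the classes of the $v_a$ with $p_a=p$. Then $l_a=p+q_a-n$. Consider
the Gram matrix
\[
G_{ab}(\tau)=S(e^{i\tau N}v_a,e^{i\tau N}v_b)
=i^{-n}\sum_r\frac{(2i\tau)^r}{r!}\,Q(N^rv_a,\bar v_b).
\]
By \eqref{deligne}, $N^rv_a$ pairs only with the components of $\bar v_b$
whose first index is $n-p_a+r$. Hence the component of $\bar v_b$ in
$I^{q_b,p_b}$ contributes only to the term $r=p_a+q_b-n$, and the other
components contribute only to smaller $r$. It follows that
\begin{equation}\label{scale}
G_{ab}(\tau)=\tau^{p_a-n}\big(G^0_{ab}+O(\tau^{-1})\big)\tau^{q_b},
\end{equation}
where $G^0$ is the Gram matrix at $\tau=1$ for the mixed Hodge structure
$\Gr^WV$, with the induced $Q$ and $N$. This structure is split over
$\R$. By Theorem~\ref{hodge}(3), the principal submatrix of $G^0$ with
indices $p_a\geq r$ is invertible for every $r$.

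In a polarized Hodge structure, $H^{p,n-p}$ is the $S$-orthogonal
complement of $F^{p+1}$ in $F^p$. So, with the subscripts $p$ and $>$
denoting the index sets $p_a=p$ and $p_a>p$, we have
\begin{equation}\label{schur}
(-1)^ph=G_{pp}-G_{p>}\,G_{>>}^{-1}\,G_{>p}.
\end{equation}
Substitute \eqref{scale}. The powers of $\tau$ belonging to the index set
$>$ cancel, and we get
\[
h_{ab}(\tau)=\big(h^0_{ab}+O(\tau^{-1})\big)\tau^{l_b}
\]
with $h^0$ invertible. This gives the determinant and the bound
$h_{ab}=O(\tau^{l_b})$. Since $h$ is Hermitian, we also have
$h_{ab}=O(\tau^{l_a})$.
\qed

\medskip
{\bf Proof of Theorem~\ref{thm11}.} Let $h$ be the matrix of the Hodge
norm in a holomorphic frame of $\bar E^p$. Lift the frame to $\bar F^p$
and complete it by a frame of $\bar F^{p+1}$. Formula~\eqref{schur}
expresses $h$ by the entries \eqref{gram}, and
$\det h=\pm\Delta_p/\Delta_{p+1}$. So the entries of $h$ and $h^{-1}$ lie
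in $\mathcal R$, and the first condition of goodness follows from
Proposition~\ref{ring}.

We claim that the entries of $(\xi_jh)h^{-1}$ lie in $\mathcal B$. Fix
$J$ and write $\xi=\xi_j$. Choose an open ball $O\subset Y_J$ on which
the spaces $\Psi^q(t)\cap W^J_l$ have constant dimension. On $O$ there is
a holomorphic frame $\{e_a\}$ of $\Psi^p/\Psi^{p+1}$ adapted to $W^J$.
Let $n+l_a$ be the weights. Then
\[
h_J=g\,h'\,g^*,
\]
where $g$ is an invertible holomorphic matrix on $O$, and $h'$ is the
matrix of the same Hermitian form in the frame $\{e_a\}$. We have
$\xi g^*=0$, and so
\begin{equation}\label{gauge}
(\xi h_J)h_J^{-1}=(\xi g)g^{-1}+g\,(\xi h')h'^{-1}g^{-1}.
\end{equation}

Fix $t\in O$ and numbers $\alpha_i>0$, and put $y_i=\tau\alpha_i$ for
$i\in J$. By \eqref{gram}, $h'$ becomes the matrix of Lemma~\ref{key} for
$(W^J,\Psi_J(t))$ and $N=\sum_{i\in J}\alpha_iN_i$. For general $t$ and
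$\alpha$, the order of growth in $\tau$ of a rational function is its
degree. Therefore
\[
\deg_Jh'_{ab}\leq l_b,\qquad \deg_J\det h'=\sum l_a .
\]
Let $D$ be the diagonal matrix with entries $(\sum_{i\in J}y_i)^{l_a}$.
The entries of $h'D^{-1}$ have degree $\leq0$, and its determinant has
degree $0$. So the entries of its inverse have degree $\leq0$. Since
$\xi$ does not raise degrees, the entries of $(\xi h')D^{-1}$ also have
degree $\leq0$. Hence the same is true of
\[
(\xi h')h'^{-1}=\big((\xi h')D^{-1}\big)\big(h'D^{-1}\big)^{-1}.
\]
The matrices $g$ and $\xi g$ do not involve the $y_i$ with $i\in J$. So
\eqref{gauge} proves the claim.

Now $\pa h\cdot h^{-1}=\sum_j(\xi_jh)h^{-1}\eta_j$. By
Proposition~\ref{ring}, the coefficients and all their iterated
derivatives along the $\xi_i$ and $\bar\xi_i$ are bounded. Since the
$d\eta_j$ have Poincar\'e growth, this completes the proof.
\qed

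\medskip
{\bf Proof of Corollary~\ref{cor11}.} By Tian~\cite{Ti}, the
Kodaira-Spencer isomorphism $TM\to\Hom(E^n,E^{n-1})$ carries the
Weil-Petersson metric to the metric induced by the Hodge norms on the
primitive cohomology. The connection matrices of duals, tensor products
and determinants are linear expressions with constant coefficients in
those of the factors. So these operations preserve goodness.
\qed

\begin{rem}
Theorem~\ref{thm11} is false for the bundles $\bar F^p$ themselves. Take
a degenerating family of elliptic curves with period $z$, and the frame
$e_2+ze_1,\ e_1$ of $\bar F^0$. Then
$h=\left(\begin{smallmatrix}2y&c\\ \bar c&1/y\end{smallmatrix}\right)$
with a constant $c$ of modulus $1$. One entry of $\pa h\cdot h^{-1}$ is
$-2c\,\pa y$, which is a nonzero multiple of $dt/t$.
\end{rem}

\section{K3 surfaces over a Shimura curve}\label{k3}

Let $B$ be the quaternion algebra over $\Q$ ramified exactly at $3$ and
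$5$. Neither prime splits in $\Q(\sqrt{-15})$, so $B$ contains an element
$\mu$ with $\mu^2=-15$. Let $\mathfrak O$ be a maximal order containing
$\mu$, and let $\mathfrak O^1$ be its group of units of reduced norm $1$.
We use the following standard facts~\cite{Vo}. The elements of
$\mathfrak O$ whose norm is divisible by $15$ form a two-sided ideal
$\mathfrak d=\mathfrak O\mu=\mu\mathfrak O$, and
$\mathfrak O/\mathfrak d\cong\mathbb F_9\times\mathbb F_{25}$. The dual
of $\mathfrak O$ for the form $\trd(xy)$ is
$\mathfrak d^{-1}=\frac1{15}\mathfrak d$. The quotient of the upper half
plane $\HH$ by $\mathfrak O^1$ is a compact curve of genus $1$, with two
elliptic points of order $3$ and none of order $2$.

Define the lattice
\[
T=\{x\in\mathfrak d:\ \trd x=0\},\qquad (x,y)=\tfrac1{15}\trd(xy).
\]
Since $(x,x)=-\frac2{15}\nrd x$, it is even of signature $(2,1)$. Its
roots, that is, its vectors of square $-2$, are the
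$\delta\in\mathfrak O$ with $\delta^2=-15$. The reflection in a root is
$s_\delta(x)=-\delta x\delta^{-1}$. Identify $T_\R$ with
$\mathfrak{sl}_2(\R)$, and send $\tau\in\HH$ to the line spanned by
$e_\tau=\left(\begin{smallmatrix}\tau&-\tau^2\\1&-\tau\end{smallmatrix}\right)$.
This identifies $\HH$ with a component of the period domain of $T$, and
$(e_\tau,\bar e_\tau)=\frac4{15}({\rm Im}\,\tau)^2$.

Let $\Gamma_0\subset O(T)$ be the group of conjugations by
$\mathfrak O^1$, and let $\Gamma=\Gamma_0\cup\Gamma_0s_\mu$. This group
acts faithfully on $\HH$. The elements of $\Gamma_0s_\mu$ act as the
elements of $\mathfrak O$ of norm $15$, and they include all the
$s_\delta$.

\begin{lemma}\label{group}
The group $\Gamma$ acts trivially on $T^*/T$. The quotient map is a map
$z:\HH\to\PP^1$ with five branch points $\beta_1,\dots,\beta_4,\infty$.
The stabilizer of a point over $\beta_i$ is generated by the reflection
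in a root, and the stabilizer of a point over $\infty$ has order $3$.
\end{lemma}

{\bf Proof.} The dual of $\mathfrak d$ for the form $(\,,\,)$ is
$\mathfrak O$, and $T$ is primitive in $\mathfrak d$. Hence
$T^*=\mathfrak O/\Z$ and $T^*/T=\mathfrak O/(\Z+T)$. Computing one prime
at a time, we find that this group is
$\Z/2\times\mathbb F_9/\mathbb F_3\times\mathbb F_{25}/\mathbb F_5$.
Since $\mathfrak O/\mathfrak d$ is commutative, $\Gamma_0$ acts trivially
on it. So does the reflection in any root.

The element $s_\mu$ induces an involution of the genus one curve
$\Gamma_0\backslash\HH$, and it fixes the point of $\HH$ orthogonal to
$\mu$. So the involution has exactly four fixed points, and the quotient
is $\PP^1$. An element $x\in\mathfrak O$ of norm $15$ has
$\trd x\in15\Z$. If it fixes a point of $\HH$, then $(\trd x)^2<60$, so
$x$ is a root. Thus every element of $\Gamma\setminus\Gamma_0$ with a
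fixed point is a reflection. Stabilizers are cyclic, so those over the
four fixed points have order $2$. Consequently the involution
interchanges the two elliptic points of order $3$.
\qed

\begin{prop}\label{family}
There are a normal projective threefold $\mathcal K\to\PP^1$, and a
generator $\omega$ of its relative canonical bundle over
$\C=\PP^1\setminus\{\infty\}$, with the following properties.
\begin{enumerate}
\item $\mathcal K$ is nonsingular over $\C$. The fiber over each
$\beta_i$ is a K3 surface with one node, and the other fibers over $\C$
are smooth K3 surfaces.
\item The periods of the fibers are given by the inverse of $z$. The
monodromy is trivial on the complement $T^\perp$ of $T$ in the K3
lattice, which has rank $19$.
\item After the base change $z=u^{-3}$ and normalization, the family is
smooth near $u=0$, and $u^{-2}\omega$ generates its relative canonical
bundle there.
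\item The group $\Z/3$ acts on the fiber $u=0$, fixing six disjoint
smooth rational curves and nine isolated points.
\item $\|\omega\|^2(z)\asymp(1+|z|)^{-4/3}$ on $\C$.
\end{enumerate}
\end{prop}

{\bf Proof.} We use the Torelli theorems, the surjectivity of the period
map, and the separatedness of the moduli of polarized K3 surfaces with
rational double points (see \cite{Hu}, \cite{Vi}).

An even lattice of rank $3$ embeds primitively in the K3 lattice
$\Lambda$. By Lemma~\ref{group}, the action of $\Gamma$ extends to
$\Lambda$ as the identity on $T^\perp$. The hyperplanes $v^\perp$, for
$v\in(T^\perp)^*$ with $-2\leq v^2<0$, are locally finite in the positive
cone of $T^\perp$. Choose a primitive $H\in T^\perp$ with $H^2>0$ lying
on none of them. Suppose that a root $\delta\in\Lambda$ is orthogonal to
$H$ and to $e_\tau$. Its projection to $T_\R$ has square $\leq0$, so its
projection $v$ to $T^\perp_\R$ has $v^2\geq-2$. The choice of $H$ forces
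$v=0$, that is, $\delta\in T$. Hence such roots exist only when $\tau$
lies over some $\beta_i$, and then there is exactly one pair $\pm\delta$.

Locally on $\HH$, take the family of marked K3 surfaces with periods
$e_\tau$ on which $H$ is nef, and map it by $|3H|$. We get a flat family
of polarized K3 surfaces, which are smooth except for one node at the
points over the $\beta_i$. Away from these points, the global Torelli
theorem gives unique isomorphisms that glue the local families, and
unique isomorphisms that lift the action of $\Gamma$. By separatedness
they extend over the nodal fibers. Thus we have a family
$\pi:\mathcal S\to\HH$ with an action of $\Gamma$. Put
$\mathcal K=\Gamma\backslash\mathcal S$. If $\mathcal L$ is a locally
defined line bundle of class $H$ and $r={\rm rank}\,\pi_*\mathcal L$,
then $\mathcal L^r\otimes\pi^*(\det\pi_*\mathcal L)^{-1}$ is globally
defined and $\Gamma$-linearized. So $\mathcal K$ is projective. Property
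(2) holds by construction.

To prove (1), take a point of $\HH$ fixed by $s_\delta$, with a
coordinate $u$ such that $z-\beta_i=u^2$. Let $S_0$ be the nodal fiber.
Specialization identifies $H^2(S_0,\Q)$ with $\delta^\perp$. So the
automorphism of $S_0$ induced by $s_\delta$ acts trivially on the second
cohomology of the minimal resolution, and it is the identity. It follows
that the anti-invariant functions on $\mathcal S$ are divisible by $u$.
Hence $\mathcal K$ has the fiber $S_0$, and $\mathcal S$ is its pull-back
to the $u$-disc. At the node, $\mathcal K$ has an equation
$x_1^2+x_2^2+x_3^2=(z-\beta_i)^e$ with $e\geq1$. The vanishing cycle is
$\pm\delta$, and the period of a generating two-form on it vanishes to
order $e$ in $u$. But $(e_\tau,\delta)$ has a simple zero, because the
line $\delta^\perp$ is not tangent to the conic in $\PP(T_\C)$. So $e=1$
and $\mathcal K$ is nonsingular.

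Trivialize the Hodge line bundle of $\mathcal K$ over $\C$ by an
algebraic section $\omega$. On $\HH$, this is a $\Gamma$-invariant
meromorphic section of the tautological bundle, with zeros or poles only
over $\infty$. Let $e'$ be its order there. The first Chern form of the
tautological bundle is $\frac1{2\pi}$ times the hyperbolic area form. So
the Gauss-Bonnet formula gives
\[
\frac{e'}3=-2+4\cdot\frac12+\frac23=\frac23 .
\]
This proves (3). The norm of $\omega$ is continuous and positive on $\C$,
so (5) follows from (3).

Finally, an element of order $3$ in $\Gamma$ is a rotation of $T_\R$. It
induces a non-symplectic automorphism of the fiber it fixes, with an
invariant lattice of rank $20$. By the classification of Artebani and
Sarti~\cite{AS}, the fixed locus of such an automorphism is as stated in
(4).
\qed

\section{Diameter of the moduli space}\label{diam}

Let $U_3$ be the set of the polynomials $g(s)=s^3+as+b$, and $U_2$ the
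set of the polynomials $g(s)=s^2+b$, for which no $\beta_i$ is a critical
value. We write $U$ for either of them. For $g\in U$, let $X'_g$ be the
normalization of the pull-back of $\mathcal K$ by $g:\PP^1\to\PP^1$. Let
$f:X_g\to\PP^1$ be the blow-up of $X'_g$ along its reduced singular
locus, and put
\[
\Omega_g=ds\wedge g^*\omega .
\]

\begin{prop}\label{cy}
The $X_g$ form a smooth projective family of simply connected threefolds
over $U$, and $\Omega_g$ is holomorphic and nowhere zero. The Hodge
numbers $(h^{1,1},h^{2,1})$ are $(20,2)$ over $U_3$ and $(41,1)$ over
$U_2$.
\end{prop}

{\bf Proof.} Since $g$ is unramified over the $\beta_i$, the threefold
$X'_g$ is nonsingular over $s\neq\infty$, and $\Omega_g$ has no zeros or
poles there. There are $12$ nodal fibers in the cubic case and $8$ in the
quadratic case.

For a cubic, $u=g^{-1/3}$ is a coordinate at $s=\infty$, and $ds$ has a
double pole. By Proposition~\ref{family}(3), the fiber at infinity is
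smooth and $\Omega_g$ is a generator along it. So $X_g=X'_g$, and the
Euler number is $2\cdot24-12=36$.

For a quadratic, put $s=v^{-3}$, so that $u=v^2(1+bv^6)^{-1/3}$. Near
infinity, $X'_g$ is the quotient by $\Z/3$ of a smooth family over the
$v$-disc. On this family $\Omega_g=-3v^{-4}dv\wedge\omega$ is an
invariant generator of the canonical bundle. So the group acts with
determinant $1$ at its fixed points. By Proposition~\ref{family}(4), the
singularities of $X'_g$ are six rational curves of $A_2$ points and nine
points of type $\frac13(1,1,1)$. One blow-up resolves them crepantly, and
it adds $2\cdot6+9=21$ components to the fiber. The fixed locus has Euler
number $21$, and each of its points is replaced by a set of Euler number
$3$. So the fiber at infinity has Euler number $(24-21)/3+3\cdot21=64$,
and $X_g$ has Euler number $24-8+64=80$. In both cases the construction
can be carried out over $U\times\PP^1$, and it gives a smooth projective
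family.

Every fiber of $f$ has a component of multiplicity one; at infinity in
the quadratic case, take an exceptional plane, along which $v^3$ vanishes
simply. The general fiber and the base are simply connected, and so $X_g$
is simply connected. By Serre duality $h^{0,2}=h^{0,1}=0$, and $H^2(X_g)$
is spanned by divisors.

By the global invariant cycle theorem, the image of $H^2(X_g,\Q)$ in the
cohomology of a smooth fiber contains $T^\perp$. It is orthogonal to all
the periods, which span $T_\C$. So it has rank $19$. The kernel is
spanned by the components of the fibers. Hence $h^{1,1}=19+1=20$ for
cubics and $h^{1,1}=19+1+21=41$ for quadratics. The Euler number is
$2(h^{1,1}-h^{2,1})$, and this gives $h^{2,1}$.
\qed

\medskip
Thus $\dim U=h^{2,1}$. The next lemma shows that no parameter is wasted.

\begin{lemma}\label{effective}
There is no curve in $U$ along which the $X_g$ are all isomorphic.
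\end{lemma}

{\bf Proof.} Otherwise, by the Fischer-Grauert theorem, the family is
trivial over a nonconstant disc $\{g_t\}$. The fibration $f$ is given by
the complete linear system of a line bundle, which is rigid because
$H^1(\OO)=0$. So the fibrations agree up to automorphisms $\phi_t$ of
$\PP^1$, depending continuously on $t$, with $\phi_0={\rm id}$. Since
$\phi_t$ matches the singular fibers, it maps $g_0^{-1}(\beta_i)$ to
$g_t^{-1}(\beta_i)$ for each $i$. These fibers are reduced, and a
rational function is determined by three of its fibers. Hence
$g_t\circ\phi_t=g_0$, and the critical values of $g_t$ are constant. But
they determine $b$ and $a^3$, which is a contradiction.
\qed

\medskip
We now estimate the Weil-Petersson potential on the whole of $U$. The
point of the following lemma is that no logarithmic factor appears.

\begin{lemma}\label{norm}
Uniformly on $U$, we have
\[
\|\Omega_g\|^2\asymp\prod_c(1+|c|)^{-1/3},
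\]
where $c$ runs over the finite critical values of $g$, counted with
multiplicity.
\end{lemma}

{\bf Proof.} By Fubini's theorem and Proposition~\ref{family}(5),
\[
\|\Omega_g\|^2\asymp I(g)=\int_\C(1+|g(s)|)^{-4/3}\,dA(s).
\]
First let $g$ be a cubic, with critical points $\pm r$. Put $c_1=g(r)$
and $c_2=g(-r)$. Then $g(r+x)=c_1+3rx^2+x^3$ and $c_2=c_1+4r^3$. Let
$A_i=1+|c_i|$, and choose the sign of $r$ so that $A_1\leq A_2$. The
substitution $s=r+A_1^{1/2}A_2^{-1/6}x$ gives
\[
I(g)=(A_1A_2)^{-1/3}\int_\C\big(\eps+|q(x)|\big)^{-4/3}dA(x),\qquad
q(x)=\kappa+3\rho x^2+\nu x^3,
\]
where $\eps=1/A_1$, $\kappa=c_1/A_1$, $\rho=rA_2^{-1/3}$ and
$\nu=(A_1/A_2)^{1/2}$. These parameters lie in the compact set defined by
\begin{equation}\label{compact}
0\leq\eps,\nu\leq1,\qquad \eps+|\kappa|=1,\qquad
\nu^2\eps+|\nu^2\kappa+4\rho^3|=1.
\end{equation}
The last integral is clearly bounded below on this set. We show that it
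is locally bounded above.

In the coordinate $w=1/x$, the integrand is
\[
\big(\eps|w|^3+|\nu+3\rho w+\kappa w^3|\big)^{-4/3}dA(w).
\]
It is singular at $w=0$ only if $\nu=0$. Then $\rho\neq0$ by
\eqref{compact}, so $w=0$ is a simple zero of the polynomial. At a finite
point, the integrand is singular only if $\eps=0$ and $q(x)=0$. The
critical values of $q$ are $\kappa$ and, if $\nu\neq0$,
$\kappa+4\rho^3/\nu^2$. By \eqref{compact}, neither vanishes when
$\eps=0$. So again the zero is simple. Near a simple zero the polynomial
is a local coordinate, uniformly for nearby values of the parameters, and
the exponent $4/3$ is less than $2$. Since $\PP^1$ is compact, the upper
bound follows.

For a quadratic, put $A=1+|b|$ and $s=A^{1/2}x$. Then
\[
I(g)=A^{-1/3}\int_\C(\eps+|\kappa+x^2|)^{-4/3}dA(x)
\]
with $\eps+|\kappa|=1$, and the same argument applies.
\qed

\medskip
The last ingredient is the easy direction of Wang's criterion
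(cf. \cite{Wa}, \cite{Mo}), in a form that controls the diameter. We use
the notation of \S\ref{pre}.

\begin{lemma}\label{finite}
Let $\bar M$ be compact and connected, and suppose that $F^n$ is a line
bundle. Assume that near every point of $Y$, a generator $\tilde a$ of
$\bar F^n$ satisfies $N_ja(t)=0$ on $\{t_j=0\}$ for all $j\leq k$. Then
$M$ has finite diameter for the pseudo-metric given by the curvature of
$F^n$.
\end{lemma}

{\bf Proof.} The vector $N_1^{r_1}\cdots N_k^{r_k}a(t)$ is divisible by
every $t_j$ with $r_j>0$. Let the arguments of the $t_j$ be bounded, and
expand the exponential in $\tilde a$. We see that $\tilde a\to a(0)$ as
$t\to0$. We also see that $|\pa\tilde a/\pa t_j|\leq Cy_j^n$ for
$j\leq k$, and that the other first derivatives are bounded.

The vector $a(0)$ is killed by $\sum N_j$, so it lies in $W^k_n$. Since
$\Psi^n(0)\cap W^k_{n-1}=0$, it gives a nonzero primitive class of type
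$(n,0)$ in $\Gr_n^{W^k}$. Hence $S(a(0),a(0))\neq0$. The squared length
of a tangent vector $v$ is
\[
\frac{|S(\pa_v\tilde a,\tilde a)|^2-S(\pa_v\tilde a,\pa_v\tilde a)\,S(\tilde a,\tilde a)}
{S(\tilde a,\tilde a)^2}.
\]
So near $0$ the pseudo-metric is bounded by a multiple of
$\sum_{j\leq k}y_j^{2n}|dt_j|^2+\sum_{j>k}|dt_j|^2$, for which the
punctured polydisc has finite diameter. The lemma follows from the
compactness of $\bar M$.
\qed

\medskip
{\bf Proof of Theorem~\ref{thm12}.} Let $X$ be any of the $X_g$, let $L$
be ample on $X$, and let $\mathcal M$ be the connected moduli space
containing $(X,L)$. By \cite{Ti} and \cite{Vi}, it is an irreducible
quasi-projective orbifold of dimension $h^{2,1}$. The monodromy of the
family over $U$ on $H^2(X,\Z)$ fixes an ample class, so it is finite by
the Hodge index theorem. Hence $L$ extends over a finite covering of $U$,
and it stays ample over a dense Zariski open set $U'$. By
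Proposition~\ref{cy} and Lemma~\ref{effective}, the map
$U'\to\mathcal M$ is dominant and generically finite.

Choose a smooth connected quasi-projective variety $M$ with a proper,
generically finite map onto $\mathcal M$, induced by a family over $M$.
We may assume that $M$ has a compactification by a divisor $Y$ of normal
crossings, with unipotent local monodromy on $H^3$. Take a small general
disc transversal to a component $\{t_j=0\}$ of $Y$. After a finite base
change, the family over the punctured disc is induced by a map
$t\mapsto g_t\in U$ that is meromorphic at $t=0$. The critical values of
$g_t$ are Puiseux series. So Lemma~\ref{norm} gives
\[
\|\Omega_{g_t}\|^2\asymp|t|^\alpha
\]
for some $\alpha\in\Q$.

On the other hand, let $\tilde a$ be a generator of $\bar F^3$ on the
disc. By Schmid's theorem (see \cite{Wa}),
$\|\tilde a\|^2\asymp(-\log|t|)^d$, where $d$ is the largest integer such
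that $N_j^d$ does not kill the value of $a$ at the center. The quotient
$\Omega_{g_t}/\tilde a$ is a holomorphic function of polynomial growth on
the punctured disc, and hence it is meromorphic. If $r$ is its order at
$0$, then $|t|^{\alpha-2r}\asymp(-\log|t|)^d$. This forces $d=0$. Thus
$N_ja=0$ at a general point of $\{t_j=0\}$, and therefore at every point.

By Lemma~\ref{finite}, $M$ has finite diameter for the pull-back of the
Weil-Petersson metric. The map $M\to\mathcal M$ is surjective and does
not increase distances, so $\mathcal M$ has finite diameter. Finally, any
one-parameter algebraic degeneration in $\mathcal M$ lifts, after a base
change, to a disc in $\bar M$. Its monodromy logarithm is a combination
of the $N_j$ at the center of the disc, so it kills the limit of $F^3$.
By Wang's criterion, the degeneration is at finite distance.
\qed

\medskip
The moduli spaces of Theorem~\ref{thm12} are bounded, but they are not
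compact. Indeed, by a theorem of Fang and Lu~\cite{FL}, the moduli space
of a simply connected Calabi-Yau threefold with Euler number greater than
$-24$ contains no complete curve. We close with the part of the usual
expectation that our examples leave intact.

\begin{qu}
The moduli space of a polarized simply connected Calabi-Yau threefold
with $h^{2,1}>0$ is never compact.
\end{qu}

\end{document}
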